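\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Id{\mathrm{Id}}
\def\e{\varepsilon}
\def\la{\lambda}
\def\w{\omega}
\def\B{\mathcal B}
\def\C{\mathcal C}
\def\D{\mathcal D}
\def\QED{\hfill$\square$}

\begin{document}

\title[Accessibility for center bunched diffeomorphisms]
{Accessibility and stable ergodicity\\ for center bunched diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $C^2$ center bunched partially hyperbolic diffeomorphisms, with center
of any dimension and without assuming dynamical coherence.

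We prove that every accessibility class is an injectively immersed $C^1$ submanifold
and that accessibility persists under $C^1$ small perturbations.

We then show that accessibility is $C^r$ dense among such diffeomorphisms for
$2\le r\le\infty$, also in the volume preserving and symplectic categories. Together
with a theorem of Burns and Wilkinson, this proves the stable ergodicity conjecture
of Pugh and Shub for center bunched diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Introduction}
A central problem of partially hyperbolic dynamics is to decide how often ergodicity
survives perturbation. Pugh and Shub \cite{PS97,PS00} conjectured that stable
ergodicity is $C^r$ dense among volume preserving partially hyperbolic
diffeomorphisms. They split the problem into two conjectures: accessibility implies
ergodicity, and accessibility holds on an open and dense set. Burns and Wilkinson
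\cite{BW10} proved the first one for center bunched diffeomorphisms. We prove the
second one for the same class. The results on accessibility classes are stated in
Section \ref{classes}, and the applications to density and ergodicity in
Section \ref{density}.

Let $M$ be a compact connected manifold of dimension $d$. A diffeomorphism $f$ of $M$
is {\em partially hyperbolic} if there are an invariant splitting
$TM=E^s\oplus E^c\oplus E^u$ with $E^s$ and $E^u$ nontrivial, a Riemannian metric, and
positive continuous functions $\nu,\hat\nu<1$ and $\gamma,\hat\gamma$ such that
$$
\|Df(v^s)\|<\nu<\gamma<\|Df(v^c)\|<\hat\gamma^{-1}<\hat\nu^{-1}<\|Df(v^u)\|
$$
for all unit vectors $v^*\in E^*_x$, where the functions are evaluated at $x$. It is
{\em center bunched} if the functions can be chosen with
\begin{equation}\label{bunching}
\nu<\gamma\hat\gamma\quad\text{and}\quad\hat\nu<\gamma\hat\gamma .
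\end{equation}
This condition is $C^1$ open. It holds whenever $Df|E^c$ is close enough to conformal.

The bundles $E^s$ and $E^u$ are tangent to foliations $W^s$ and $W^u$. The
{\em accessibility class} $AC_f(x)$ consists of the points that can be reached from
$x$ by finitely many arcs, each lying in a leaf of $W^s$ or $W^u$. We say that $f$ is
{\em accessible} if $AC_f(x)=M$, and {\em stably accessible} if all diffeomorphisms
$C^1$ close to $f$ are accessible.

\subsection{Structure and stability of accessibility classes}\label{classes}$\;$
\vskip.1cm
\noindent{\bf Assumptions.} Throughout the paper $f$ is a $C^2$ center bunched
partially hyperbolic diffeomorphism of $M$. We do not assume that it preserves a
volume or that $E^c$ is integrable.
\vskip.1cm

The foliations $W^s$ and $W^u$ are typically only H\"older, so the orbit theorems of
control theory do not apply to them. Whether the classes are nevertheless manifolds was
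asked in \cite{HHU07}, and Wilkinson \cite{W} conjectured that under bunching they are
smooth immersed submanifolds. J.~Rodriguez Hertz and V\'asquez \cite{RV} treated
dynamically coherent diffeomorphisms with two-dimensional center, using the topology
of the plane. Our first theorem gives $C^1$ regularity for every center dimension.

\begin{theorem}\label{manifold}
Every accessibility class of $f$ is an injectively immersed $C^1$ submanifold of $M$
whose tangent spaces contain $E^s\oplus E^u$.
\end{theorem}

The proof produces $C^0$ robust parametrizations of pieces of the classes, and this
yields the next result.

\begin{theorem}\label{stable}
{\bf (i)} The function $(g,y)\mapsto\dim AC_g(y)$ is lower semicontinuous, where $g$
ranges over the $C^2$ center bunched diffeomorphisms with the $C^1$ topology.

\noindent{\bf (ii)} If $f$ is accessible, then it is stably accessible.
\end{theorem}

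Without bunching, part (ii) was proved by Didier \cite{D} for $\dim E^c=1$ and by Avila
and Viana \cite{AV} for $\dim E^c=2$. We are not aware of a general result for a center
of higher dimension.

\subsection{Applications to density of accessibility and stable ergodicity}
\label{density}
Let $r\ge2$ be an integer or $\infty$. We denote by $\D^r$ any one of the following
spaces with the $C^r$ topology: all center bunched partially hyperbolic $C^r$
diffeomorphisms of $M$, those preserving a given smooth volume, or those preserving a
given smooth symplectic form.

\begin{theorem}\label{dense}
The accessible diffeomorphisms form a $C^1$ open and $C^r$ dense subset of $\D^r$.
\end{theorem}

Dolgopyat and Wilkinson \cite{DW} proved that stable accessibility is $C^1$ dense. For
$r\ge2$, density was obtained for one-dimensional center in \cite{HHU08,BHHTU}. For
two-dimensional center it was obtained for center bunched skew products in \cite{AV},
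and for stably dynamically coherent systems with strong bunching in \cite{LP}. The
closest result in arbitrary center dimension is due to Leguil and Zhang \cite{LZ}. In
addition to center bunching it requires dynamical coherence, strong pinching, and either
a uniformly compact center foliation or $C^1$ center-stable and center-unstable
foliations.

A volume preserving $C^2$ diffeomorphism is {\em stably ergodic} if all volume preserving
$C^2$ diffeomorphisms in some $C^1$ neighborhood of it are ergodic. By
\cite[Theorem 0.1]{BW10}, a volume preserving $C^2$ center bunched accessible
diffeomorphism is ergodic. Hence Theorems \ref{stable} and \ref{dense} give the following.

\begin{corollary}
Every volume preserving $C^2$ center bunched accessible diffeomorphism is stably
ergodic. Stable ergodicity is $C^r$ dense among volume preserving center bunched
partially hyperbolic $C^r$ diffeomorphisms, $2\le r\le\infty$.
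\end{corollary}

In the $C^1$ topology, density of stable ergodicity was proved without bunching by Avila,
Crovisier and Wilkinson \cite{ACW}.

\begin{remark}
Our arguments use \eqref{bunching} in an essential way, and we prove nothing about the
conjectures of Pugh and Shub without it. We also do not address regularity of the classes
beyond $C^1$.
\end{remark}

Our holonomy estimate draws on the work of Kalinin and Sadovskaya \cite{KS} on rigidity of toral
automorphisms. They show that the holonomy of a foliation is differentiable, with
derivative given by the holonomy of a linear cocycle, by iterating up to a time that
depends on the size of the displacement \cite[Lemma 4.3]{KS}. They then obtain smoothness
of a conjugacy from the fact that limits of such holonomies form a group of translations.
The first step is adapted in Proposition \ref{holonomy}, where the sharp
condition \eqref{bunching} is reached by a second difference estimate in the spirit of
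\cite{PSW,BW10}. We have no linear model, but the second step has an analogue at small scales,
where holonomies become approximate translations.

The way we compose these translations in Lemma \ref{discs} follows Yamabe's proof \cite{Y}
that a path connected subgroup of a Lie group is a Lie subgroup. For locally compact sets,
smoothness was deduced from homogeneity in \cite{RSS,W}. Accessibility classes need not be
locally compact, and Lemma \ref{graph} replaces that assumption by a degree argument.
Stable values were used to obtain stable accessibility in \cite{LZ}. From that paper we
also take the ideas of differentiating holonomies in a parameter, perturbing at slowly
recurrent corners, and excluding parameters by a dimension count.

Section \ref{hol sec} constructs the holonomies. Theorems \ref{manifold} and \ref{stable}
are proved in Section \ref{structure sec}, and Theorem \ref{dense} in
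Section \ref{dense sec}.


\section{Holonomies along $su$-paths}\label{hol sec}

\subsection{Paths and their shadows}
For Section \ref{dense sec} we need to carry a parameter. Let
$F(\theta,y)=(\theta,f_\theta y)$ be $C^2$ close to $\Id\times f$, where $\theta$ ranges
over a ball about $0$ in $\R^J$. We work over a smaller closed ball and write $\hat M$ for
its product with $M$. The case $J=0$ is that of a single diffeomorphism $g$ which is $C^2$
close to $f$. For $p=(\theta,y)$ we denote by $E^*_p$ and $W^*(p)$ the subspaces and leaves
of $f_\theta$ at $y$.

We embed $M$ in some $\R^D$ and extend $f_\theta$ to a neighborhood by composing it with
the nearest point retraction. If $N_p$ is the normal space to $M$, then
$$
\R^J\times\R^D=\R^J\oplus N_p\oplus E^s_p\oplus E^c_p\oplus E^u_p ,
$$
and we write $\pi^N_p,\pi^s_p,\pi^c_p,\pi^u_p$ for the corresponding projections.

We fix a small $r_0>0$ that depends only on $f$. A {\em leg} is a pair $(p,p')$, labeled
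$s$ or $u$, of points at distance less than $r_0$ in a leaf of $W^s$ or $W^u$ respectively.
Constant legs are allowed. A {\em path} $\w$ is a finite chain of legs. It starts at $\w^-$
and ends at $\w^+$, and $\w^{-1}$ is the reversed path. The sequence of labels is the
{\em type} of $\w$, and paths of a given type are topologized by their vertices. A set of
paths is {\em bounded} if the number of legs is bounded and their lengths are bounded away
from $r_0$.

\begin{proposition}\label{holonomy}
To each path $\w$ one can assign a linear isomorphism
$P_\w:T_{\w^-}\hat M\to T_{\w^+}\hat M$, and to each $q$ close to $\w^-$ a path $\w^q$
starting at $q$, called the {\em shadow} of $\w$, with the following properties.
\begin{itemize}
\item[{\bf (i)}] $P_\w$ is continuous in $\w$, multiplicative under concatenation, equal to
the identity for a constant leg, and $P_{\w^{-1}}=P_\w^{-1}$. It does not change the
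$\R^J$ component, and on $TM$ it is the map defined by $f_\theta$ alone.
\item[{\bf (ii)}] $\w^q$ is continuous in $(\w,q)$, and its type depends only on that of $\w$.
For $q=\w^-$ it is $\w$ with constant legs inserted. If $\w$ is constant, then $\w^q$ ends
at $q$.
\item[{\bf (iii)}] Uniformly on bounded sets of paths,
$$(\w^q)^+-\w^+=P_\w(q-\w^-)+o(|q-\w^-|).$$
\end{itemize}
For $J=0$, the estimate in {\rm(iii)} is also uniform in $g$, and $P_\w$ is jointly
continuous in $g$ and $\w$.
\end{proposition}

In (iii), $P_\w$ is applied to the tangential part of $q-\w^-$.

\subsection{Proof of Proposition \ref{holonomy}}
It suffices to treat a single leg, as we can then multiply the linear maps and concatenate
the shadows. By symmetry we consider a stable leg $(p,p')$. Using \eqref{bunching} we choose
smooth functions $\la$ and $\mu$ on $M$ with
\begin{equation}\label{rates}
\max(1,\hat\gamma^{-1})<\la<\hat\nu^{-1}\quad\text{and}\quad\nu\la<\mu<\gamma .
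\end{equation}
We put $p_j=F^jp$, $p'_j=F^jp'$, $A_j=D_{p_j}F$ and $\mu_j=\mu(p_0)\cdots\mu(p_{j-1})$, and we
define $\nu_j$ and $\la_j$ in the same way.

The map $A_j$ kills $N_{p_j}$, and $\mu$ separates its rates on $E^s$ from those on
$E^c\oplus E^u$. Suppose that $w_j\in\R^D$ satisfy $w_{j+1}=A_jw_j+R_j$ for $0\le j<n$.
Solving forward in $N\oplus E^s$ and backward in $E^c\oplus E^u$, and summing geometric
series, we get
\begin{equation}\label{dichotomy}
\sup_j\frac{|w_j|}{\mu_j}\le C\Big(|(\pi^N_p+\pi^s_p)w_0|+\frac{|w_n|}{\mu_n}
+\sup_j\frac{|R_j|}{\mu_j}\Big).
\end{equation}
If $n=\infty$ and $w_j=O(\mu_j)$, the same holds without the middle term.

\vskip.15cm
\noindent{\it Construction of the shadow.}
Let $\hat E^{cs}_p$ be the space of vectors in $T_p\hat M$ whose forward iterates are
$O(\la_j)$. Then $\hat E^{cs}\oplus E^u$ is a dominated splitting for $F$, and $\hat E^{cs}$
projects isomorphically onto $\R^J\oplus E^s\oplus E^c$. The plaque family theorem
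\cite[Theorem 5.5]{HPS} provides locally invariant $C^1$ discs $\mathcal P(p)$, tangent to
$\hat E^{cs}_p$ at $p$ and depending continuously on $p$. Their size and slope are uniform
for $F$ close to $\Id\times f$. Thus for a small $r_1>0$ and $q_1\in\mathcal P(p)$,
\begin{equation}\label{plaque}
|F^jq_1-p_j|\le C\la_j|q_1-p|\quad\text{as long as }\ \la_j|q_1-p|\le r_1.
\end{equation}

For $*=s,u$, let $I:E^*_p\to E^*_{p'}$ be the orthogonal factor in the polar decomposition
of the orthogonal projection. It is continuous in the leg, it is the identity if $p'=p$, and
reversing the leg inverts it. For $q$ close to $p$ we define $q_1,q_2,q_3$ in the local
leaves by
$$
\begin{aligned}
&q_1\in W^u(q)\cap\mathcal P(p),\\
&q_2\in W^s(q_1)\quad\text{with}\quad\pi^s_{p'}(q_2-p')=I\pi^s_p(q_1-p),\\
&q_3\in W^u(q_2)\quad\text{with}\quad\pi^u_{p'}(q_3-p')=I\pi^u_p(q-p).
\end{aligned}
$$
These points exist, are unique and vary continuously, since local leaves are graphs of small
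slope. The shadow is the path $(q,q_1,q_2,q_3)$. If $q=p$, then $q_1=p$ and $q_2=q_3=p'$.
If $p'=p$, then $q_2=q_1$ and $q_3=q$. This proves (ii).

\vskip.15cm
\noindent{\it The main estimate.}
Let $\delta=|q-p|$, so that $|q_1-p|\le C\delta$, and let $n=n(\delta)$ be the last time at
which $C\la_n\delta\le r_1$. Then $n\to\infty$ as $\delta\to0$, and $\la_n\delta$ is
comparable to $r_1$. For $0\le j\le n$ we set
$$
a_j=F^jq_1-p_j,\qquad b_j=F^jq_2-p'_j,\qquad w_j=b_j-a_j .
$$
By \eqref{plaque}, $|a_j|\le C\la_j\delta$. Since
$w_j=(F^jq_2-F^jq_1)-(p'_j-p_j)$ and both pairs lie in stable leaves, we have $w_j\in\R^D$
and $|w_j|\le Cr_0\nu_j$. Further, $w_{j+1}=A_jw_j+R_j$ with
$$
R_j=\int_0^1\big(D_{p'_j+tb_j}F-A_j\big)w_j\,dt
+\int_0^1\big(D_{p'_j+tb_j}F-D_{p_j+ta_j}F\big)a_j\,dt .
$$
As $DF$ is Lipschitz, it follows that
$$
|R_j|\le C(r_0+r_1)|w_j|+C\nu_j\la_j\delta .
$$
By the choice of $q_2$ we have $|\pi^s_{p'}b_0|\le C\delta$, and $|\pi^N_{p'}b_0|\le C|b_0|^2$.
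The projections at $p$ and $p'$ are close, so $|(\pi^N_p+\pi^s_p)w_0|\le C\delta+\e|w_0|$,
where $\e\to0$ as $r_0\to0$. Finally, by \eqref{rates} and the choice of $n$,
$$
|w_n|/\mu_n\le C\nu_n/\mu_n\le C\la_n^{-1}\le C\delta/r_1 .
$$
We fix $r_0$ and $r_1$ so small that the terms containing $w_j$ are absorbed by the left side
of \eqref{dichotomy}. Then
\begin{equation}\label{main est}
|b_j-a_j|\le C\mu_j\,\delta\quad\text{for }0\le j\le n(\delta).
\end{equation}

\vskip.15cm
\noindent{\it The linear holonomy.}
We call $v\in\hat E^{cs}_p$ and $v'\in\hat E^{cs}_{p'}$ {\em asymptotic} if they have the same
$\R^J$ component and $|DF^jv'-DF^jv|=O(\mu_j)$. This relation is linear. It is also symmetric,
since the products of $\mu$ along the two orbits are comparable. The vector $v$ determines
$v'$ modulo $E^s_{p'}$, because the only vectors of $TM$ with iterates $O(\mu_j)$ are those
in $E^s$.

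Consider a sequence of triples $(p,p',q)$ with $\delta\to0$ along which the legs converge,
$a_0/\delta\to v$ and $b_0/\delta\to v'$. By \eqref{plaque} and \eqref{main est}, the vectors
$v$ and $v'$ are asymptotic for the limit leg, and
\begin{equation}\label{asymptotic}
|DF^jv'-DF^jv|\le C\mu_j\quad\text{for all }j\ge0 .
\end{equation}
Every unit vector $v\in\hat E^{cs}_p$ arises in this way with the leg fixed. Hence the relation
defines an isomorphism $\hat E^{cs}_p/E^s_p\to\hat E^{cs}_{p'}/E^s_{p'}$, whose inverse
corresponds to the reversed leg. It is continuous in the leg since \eqref{asymptotic} passes
to limits. Identifying $\hat E^{cs}/E^s$ with $\R^J\oplus E^c$, we write it as
$(\xi,v^c)\mapsto(\xi,Hv^c+\Xi\xi)$, and we define
$$
P_{(p,p')}(\xi+v^s+v^c+v^u)=\xi+Iv^s+(Hv^c+\Xi\xi)+Iv^u .
$$
This map satisfies (i).

The legs $(q,q_1)$ and $(q_2,q_3)$ have length $O(\delta)$, so they change all components
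other than the unstable one by $o(\delta)$. Thus the $s$ and $u$ components of $q_3-p'$ are
those required in (iii), by construction. If the estimate for the center component failed
along a sequence with $\delta\to0$, a subsequence would give asymptotic vectors $v$ and $v'$
not related by the above isomorphism. This proves (iii).

For $J=0$ we may also let $g$ vary along these sequences. Indeed, a $C^2$ bounded set is
precompact in the $C^1$ topology, and we only used that the derivative is Lipschitz. \QED

\subsection{Dependence on the parameter}
Let $X_1,\dots,X_J$ be linearly independent smooth vector fields, and let
\begin{equation}\label{family}
f_\theta=f\circ\phi_\theta,\quad\text{where $\phi_\theta$ is the time-one map of }
\e\textstyle\sum\theta_iX_i .
\end{equation}
For small $\e$ the map $F$ is $C^2$ close to $\Id\times f$. We identify $\xi\in\R^J$ with the
field $X=\e\sum\xi_iX_i$. Then at $\theta=0$ we have
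$DF(X,v)=(X,Df(v+X(y)))$ for $v\in T_yM$. We write $\|X\|_0$ and $\|X\|_1$ for the $C^0$ and
$C^1$ norms.

\begin{lemma}\label{parameter}
There are $C$ and $\kappa<1$, depending only on $f$, such that the following holds for any
leg $(y,y')$ of $f$ of length $\ell$. Let
$\mathcal E=C\kappa^T(\|X\|_0+\ell\|X\|_1)$, where $T\ge1$.
\begin{itemize}
\item[{\bf (i)}] If the leg is stable and $f^jy,\,f^jy'\notin\operatorname{supp}X$ for $0<j<T$, then
$$|\Xi X-H\pi^cX(y)+\pi^cX(y')|\le\mathcal E.$$
\item[{\bf (ii)}] If the leg is unstable and $f^{-j}y,\,f^{-j}y'\notin\operatorname{supp}X$ for
$0<j<T$, then $|\Xi X|\le\mathcal E$.
\end{itemize}
\end{lemma}

\noindent{\it Proof.} (i) Let $\kappa=\sup\la^{-1}$. We take $(X,v)\in\hat E^{cs}$ such that
$v_0=v+X(y)$ lies in $E^u$. We take $(X,v')$ asymptotic to it and put $v'_0=v'+X(y')$. Changing
$v'$ by a stable vector, we may assume that $\pi^s_y(v'_0-v_0)=0$. For $j\ge1$ let $v_j$ and
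$v'_j$ be the $M$ components of the iterates of $(X,v)$ and $(X,v')$.

For $j\le T$ we have $v_j=Df^jv_0\in E^u$. For $j\ge T$ the unstable component of $v_j$ equals
$-\sum_{i\ge j}Df^{j-i}\pi^uX(f^iy)$, which is bounded by $C\|X\|_0$, and the other components
are bounded by $C\|X\|_0\la_j/\la_T$. Hence
$$|v_j|\le C\kappa^T\la_j\|X\|_0\quad\text{for all }j\ge0.$$
The differences $w_j=v'_j-v_j$ satisfy $w_{j+1}=A_jw_j+R_j$ with
$$
|R_j|\le C\ell\nu_j\big(|w_j|+|v_j|+\|X\|_1\cdot1_{\{j\ge T\}}\big),
$$
and $|\pi^N_yw_0|\le Cr_0(|w_0|+|v_0|)$. Since $\nu_j\la_j\le\mu_j$, the estimate
\eqref{dichotomy} with $n=\infty$ gives $|v'_0|\le\mathcal E$ for a suitable $C$. It remains to
note that $\pi^cv'=H\pi^cv+\Xi X$ and $\pi^cv=-\pi^cX(y)$.

(ii) We apply the same argument to $F^{-1}$. Its derivative involves $X$ only at the points
$f^{-j}y$ and $f^{-j}y'$ with $j\ge1$, so there is no term at time zero. \QED


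\section{Proofs of Theorems \ref{manifold} and \ref{stable}}\label{structure sec}

\subsection{Small families and flat discs}
In this section $J=0$. We fix $x\in M$ and use a chart to identify a neighborhood of $x$ with
a neighborhood of $0$ in $\R^d$.

If $\w^+$ is close to the starting point of a path $\beta$, we denote by $\w*\beta$ the path
$\w$ followed by the shadow of $\beta$ from $\w^+$. Suppose that $\beta$ lies in a given bounded
set, has both ends in the chart, and satisfies $\|P_\beta-\Id\|\le\e$. By
Proposition \ref{holonomy},
\begin{equation}\label{sum}
\begin{aligned}
&|(\w*\beta)^+-\beta^+-(\w^+-\beta^-)|\le2\e\,|\w^+-\beta^-|,\\
&\|P_{\w*\beta}P_\w^{-1}-\Id\|\le2\e,
\end{aligned}
\end{equation}
provided that $|\w^+-\beta^-|$ is smaller than a constant depending on $\e$ and the bounded set.
Thus $\beta$ acts at small scales as an approximate translation. A fixed number of such
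operations, applied at a small enough scale to a bounded set of paths, yields a bounded set.

A {\em backtracking loop} is a concatenation of loops $\w\w^{-1}$, possibly with constant legs
inserted. It has $P=\Id$. Shrinking the legs one at a time contracts it to a constant path
through backtracking loops with the same type and base point.

A {\em family} is a continuous map $t\mapsto\w_t$ from a compact connected polyhedron $K$, for
example a ball, to the paths of a given type with a given starting point.

\begin{definition}
A family starting at $x$ is {\em $\e$-small} if $|\w_t^+|\le\e$ and $\|P_{\w_t}-\Id\|\le\e$
for all $t$. It is {\em $j$-essential} if for some linear map $\pi:\R^d\to\R^j$ the map
$t\mapsto\pi(\w_t^+)$ has a stable value, that is, a value taken by all continuous maps
sufficiently close to it. We denote by $k=k(x)$ the largest $j$ such that $\e$-small
$j$-essential families exist for every $\e>0$.
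\end{definition}

The paths in a small family may be long and may have many legs.

For a subspace $V\subset\R^d$ we write $v=v^\parallel+v^\perp$ with $v^\parallel\in V$ and
$v^\perp\perp V$. We denote by $B_V(\rho)$ the closed ball of radius $\rho$ in $V$, and we set
$\C_L(V)=\{v:|v^\perp|\le L|v^\parallel|\}$. An {\em $(\eta,\rho)$-disc} over $V$ is an
$\eta$-small family $\Delta_{u,t}$, where $(u,t)\in B_V(\rho)\times K$, such that
$$|\Delta^+_{u,t}-u|\le\eta\rho .$$
We omit $t$ when $K$ is a point. The theorems are derived from the following two lemmas.

\begin{lemma}[Existence of discs]\label{discs}
For every $\eta>0$ there is a bounded set of paths that contains, for each sufficiently small
$\rho$, an $(\eta,\rho)$-disc $\Delta_u$ over some $k$-dimensional subspace, with $\Delta_0$
constant.
\end{lemma}

\begin{lemma}[Discs are graphs]\label{graph}
For every $0<L\le1$ there is $C_L\ge100$ with the following property. Let $\eta\le1/C_L$, and
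consider an $(\eta,\rho)$-disc over $V$ contained in a given bounded set. If $\rho$ is
sufficiently small, depending on $\eta$ and this set, then one of the following holds.
\begin{itemize}
\item[{\bf (a)}] The difference of any two endpoints of the disc lies in $\C_L(V)$.
\item[{\bf (b)}] There is a $C_L\eta$-small $(\dim V+1)$-essential family.
\end{itemize}
The bound on $\rho$ is uniform for diffeomorphisms $C^2$ close to $f$ and base points close
to $x$, with the chart translated accordingly.
\end{lemma}

By Brouwer's theorem, the projection of the endpoints to $V$ covers $B_V(\rho/2)$. So in case
(a) the endpoints lying over the interior of $B_V(\rho/2)$ form the graph of an $L$-Lipschitz
map defined on this open ball. We call this graph the {\em plaque} of the disc.

\subsection{Proof of Theorem \ref{manifold}}
We fix $L$ and take $\eta\le1/(5C_L)$ so small that there are no $5C_L\eta$-small
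$(k+1)$-essential families. This is possible by the definition of $k$. For small $\rho$ let
$D_\rho$ be the plaque of the disc $\Delta_u$ given by Lemma \ref{discs}. It contains $x$.

\vskip.15cm
\noindent{\it Claim. Let $\w_t$, $t\in K$, be any family, with any starting point. If $\rho$ is
small enough, then all endpoints $\w_t^+$ sufficiently close to $x$ lie in $D_\rho$.}
\vskip.15cm

By compactness of $K$, it suffices to consider $t$ near a parameter $t_0$ with $\w^+_{t_0}=x$
and to find a bound on $\rho$ independent of $t_0$. Preceding all paths by $\w_{t_0}^{-1}$, we
may assume that they start at $x$ and that $\w_{t_0}$ is a backtracking loop. We take a
neighborhood of $t_0$ on which $|\w_t^+|\le\eta\rho$ and $\|P_{\w_t}-\Id\|\le\eta$. We attach to
it an arc along which $\w_{t_0}$ contracts to a constant path, and call the resulting parameter
space $K'$. These paths lie in a bounded set independent of $t_0$ and $\rho$.

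By \eqref{sum}, the paths $\Delta_u*\w_t$, $t\in K'$, form a $(5\eta,\rho)$-disc. Alternative (b)
is excluded, so its endpoints project injectively to $V$. At the free end of the arc these
endpoints are the points $\Delta_u^+$, and for $u=0$ they are the points $\w_t^+$. Since $D_\rho$
is a graph over the whole open ball, it contains the latter points. This proves the claim.

We apply the claim to the disc defining any other plaque $D'$ through $x$, obtained from
Lemma \ref{discs} with possibly different $L$, $\eta$ and $\rho$. Near $x$ we get
$D'\subset D_\rho$ for all small $\rho$, and by invariance of domain the two germs at $x$
coincide. Thus all these plaques have the same germ $D_x$, and
\begin{equation}\label{germ}
\text{the endpoints of any family that are close enough to $x$ lie in $D_x$.}
\end{equation}
Since $L$ is arbitrary, there is a $k$-dimensional subspace $T_x$ such that the secants through
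pairs of points of $D_x$ approach $T_x$ as the points tend to $x$.

Let $\w$ be a path from $x$ to $x'$. Applying \eqref{germ} at $x'$ to the family $\Delta_u*\w$,
we see that $q\mapsto(\w^q)^+$ maps the germ $D_x$ into $D_{x'}$. By
Proposition \ref{holonomy}(iii), $P_\w T_x\subset T_{x'}$. The same holds for $\w^{-1}$, so $k$
is constant on $AC_f(x)$.

Let $y$ be a point of a plaque $D$ through $x$. By \eqref{germ} at $y$, the germ of $D$ at $y$ is
contained in $D_y$, and the two coincide since $k(y)=k(x)$. Hence $D$ is the graph of a map which
is strictly differentiable at every point, that is, of a $C^1$ map. It also follows that the
plaques form a $C^1$ atlas on $AC_f(x)$ for which the inclusion into $M$ is an immersion.

By \eqref{germ}, the endpoint map of every family is continuous in this manifold topology. In
particular, local stable and unstable leaves lie in plaques, so $T_x\supset E^s_x\oplus E^u_x$
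and the class is connected. The paths of a given type starting at $x$ form a separable
topological manifold, which is covered by countably many cubes. Therefore countably many plaques
cover the class. \QED

\subsection{Proof of Theorem \ref{stable}}
Let $\Delta_u$ be a $(1/10,\rho)$-disc for $f$ at $x$ over a subspace $V$ of dimension
$k=\dim AC_f(x)$. Local stable and unstable leaves depend continuously on the point and on the
diffeomorphism in the $C^1$ topology. So for $g$ $C^1$ close to $f$ and $y$ close to $x$ we can
replace the vertices of $\Delta_u$ one after another and obtain a nearby family of $g$-paths
starting at $y$. Namely, if $z$ is the old vertex at the end of a leg labeled $*$, we take the
point $z'$ on the local leaf $W^*_g$ of the previous new vertex with $\pi^*_z(z'-z)=0$.

The new endpoints lie within $\rho/5$ of $u$, so their projections cover $B_V(\rho/2)$. If $g$ is
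$C^2$ and center bunched, then $AC_g(y)$ is a countable union of $C^1$ discs, and hence its
dimension is at least $k$. This proves (i).

If $f$ is accessible, then $k=d$. So each $x$ has a neighborhood $U_x$ such that
$U_x\subset AC_g(x)$ for all $g$ in a $C^1$ neighborhood of $f$. Finitely many sets $U_x$ cover
the connected manifold $M$, and (ii) follows. \QED

\subsection{Proof of Lemma \ref{discs}}
Here $C$ and $c$ denote positive constants that depend only on $d$. We will choose a large
integer $m$ and then a small $\e$, both depending on $\eta$. Let $\w_t$, $t\in K$, be an
$\e$-small $k$-essential family, and let $\psi(t)=\w_t^+$. A {\em $\delta$-arc} is a curve
$s\mapsto t(s)\in K$, $0\le s\le1$, whose image under $\psi$ has diameter at most $\delta$. Its
{\em chord} is the vector $\psi(t(1))-\psi(t(0))$.

First we show that for every small $\delta$ there are $\delta$-arcs with chords $v_1,\dots,v_k$
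such that
\begin{equation}\label{independent}
\Big|\sum a_iv_i\Big|\ge c\,\delta\max|a_i|\quad\text{for all }a\in\R^k.
\end{equation}
We choose the chords successively, each at distance more than $\delta/10$ from the span of the
previous ones. If this can be done $k$ times, we get \eqref{independent}. Otherwise all chords
lie within $\delta/10$ of a subspace $V'$ with $\dim V'<k$.

In that case we cover $V'$ by open sets of diameter at most $\delta/10$ with multiplicity at most
$k$. We consider the components of their preimages under the composition of $\psi$ with the
orthogonal projection to $V'$. These components are open and path connected, and they cover $K$
with multiplicity at most $k$. The image of each one under $\psi$ has diameter at most $\delta$.
Indeed, otherwise the component would contain a $\delta$-arc with a chord of length $\delta/2$,
whereas both orthogonal components of such a chord are at most $\delta/10$.

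We take a partition of unity $\{\chi_i\}$ subordinate to a finite subcover, and a point $y_i$ in
the image of the $i$th set. The map $\sum\chi_iy_i$ is $\delta$-close to $\psi$, and its image
lies in finitely many simplices of dimension less than $k$. Any linear image of this set in
$\R^k$ is nowhere dense, so a small translate of it misses any given point. For small $\delta$
this contradicts the assumption that the family is $k$-essential, and \eqref{independent}
follows.

Next we move the arcs to the origin. For a $\delta$-arc $t(s)$ with chord $v$ we set
\begin{equation}\label{centered}
\alpha_s=\w_{t(s)}*\w_{t(0)}^{-1}.
\end{equation}
This family is $C\e$-small, $\alpha_0$ is a backtracking loop, and by \eqref{sum}
$$
|\alpha_s^+|\le2\delta,\qquad|\alpha_1^+-v|\le C\e|v| .
$$
We put $\alpha_s=\alpha_0$ for $s\le0$ and $\alpha_s=\alpha_1$ for $s\ge1$. Let $\alpha^i$ be the
family obtained from the $i$th arc, and $\bar\alpha^i$ the one obtained from the same arc run
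backward. For $a\in[-m,m]^k$ we form the $*$-product, from left to right in a fixed order, of the
$2km$ paths
$$
\alpha^i_{a_i-l}\quad\text{and}\quad\bar\alpha^i_{-a_i-l},\qquad1\le i\le k,\quad0\le l<m .
$$
This gives a family $\Omega_a$, which lies in a bounded set independent of $\delta$. For each $i$,
all factors but one are either complete or backtracking loops. Hence, if $m^2\e$ is small enough,
\eqref{sum} yields
$$
\Big|\Omega_a^+-\sum a_iv_i\Big|\le C\delta+Cm^2\e\delta\le C\delta
\quad\text{and}\quad\|P_{\Omega_a}-\Id\|\le Cm\e .
$$

Let $V$ be the span of $v_1,\dots,v_k$ and let $\rho=cm\delta$. By \eqref{independent} we can use
$u=\sum a_iv_i\in B_V(\rho)$ as the parameter. Taking $m$ large and then $\e$ small, we get an
$(\eta/2,\rho)$-disc for every small $\rho$. Its central path is a backtracking loop. We
reparametrize radially and use the ball $B_V(\eta\rho/2)$ to contract this loop to a constant
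path. The result is the required $(\eta,\rho)$-disc. \QED

\subsection{Proof of Lemma \ref{graph}}
Here the constants $C$ depend only on $d$ and $L$. We take $\rho$ so small that \eqref{sum}
applies to all products below, which is a uniform condition by Proposition \ref{holonomy}. Let $Y$
be the set of endpoints of the disc, and let
$$
\delta=\max\{\,|v^\perp|-L|v^\parallel|\ :\ v=y_1-y_0,\ \ y_0,y_1\in Y\,\}.
$$
Suppose that (a) fails, so that $\delta>0$. Let the maximum be attained at
$v=\Delta^+_{u_1,t_1}-\Delta^+_{u_0,t_0}$. Then
$$
\delta\le|v^\perp|\le2\eta\rho,\qquad|v^\parallel|\le|v^\perp|/L,\qquad|u_1-u_0|\le C\eta\rho .
$$
We will slide the disc by approximately $2v$ and show that it sweeps out an essential family of
one more dimension.

We join $(u_0,t_0)$ to $(u_1,t_1)$ by a curve whose first coordinate moves along a segment. The
corresponding endpoints form a set of diameter at most $C\eta\rho$. As in \eqref{centered}, we
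obtain a $C\eta$-small family $\alpha_s$, $0\le s\le1$, with
$$
\alpha_0^+=0,\qquad|\alpha_s^+|\le C\eta\rho,\qquad|\alpha_1^+-v|\le C\eta|v| .
$$
The family $(\alpha_s*\alpha_s)*\Delta_{u,t_0}$ is $C\eta$-small. By \eqref{sum}, its endpoint map
$\Psi(s,u)$ satisfies
\begin{equation}\label{sweep}
\begin{aligned}
&\Psi(0,u)\in Y,\qquad|\Psi(s,u)-u|\le C\eta\rho,\\
&|\Psi(1,u)-\Psi(0,u)-2v|\le C\eta|v| .
\end{aligned}
\end{equation}

We define the height $h(y)=\langle y,v^\perp\rangle/|v^\perp|$ and the $L$-Lipschitz function
$$
\varphi(a)=\min_{y\in Y}\big(h(y)+L|a-y^\parallel|\big),\qquad a\in V .
$$
By the definition of $\delta$,
\begin{equation}\label{height}
\varphi(y^\parallel)\le h(y)\le\varphi(y^\parallel)+\delta\quad\text{for all }y\in Y.
\end{equation}
The projection of $Y$ covers $B_V(\rho/2)$ and $|h|\le\eta\rho$ on $Y$, so the oscillation of
$\varphi$ on this ball is at most $4\eta\rho$. Consider the points $a_i=2i\,v^\parallel$ for
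$0\le i\le n=\lceil8\eta\rho/|v^\perp|\rceil$. They satisfy $|a_i|\le20\eta\rho/L\le\rho/2$.
Hence for some $i<n$,
$$
\varphi(a_{i+1})-\varphi(a_i)\le|v^\perp|/2 .
$$
We put $a=a_{i+1}$ and $b=\varphi(a)+\frac54|v^\perp|$.

If $\Psi(0,u)^\parallel=a$, then $h(\Psi(0,u))\le\varphi(a)+\delta<b$ by \eqref{height}. If
$\Psi(1,u)^\parallel=a$, then by \eqref{sweep} the point $\Psi(0,u)^\parallel$ lies within
$C\eta|v|$ of $a_i$. Therefore
$$
h(\Psi(1,u))\ge\varphi(a_i)+2|v^\perp|-C\eta|v|\ge\varphi(a)+\tfrac32|v^\perp|-C\eta|v|>b
$$
when $C_L$ is large enough. Also, $\Psi(s,u)^\parallel\ne a$ if $|u|=\rho$.

Now consider the map $(\Psi^\parallel,h\circ\Psi):[0,1]\times B_V(\rho)\to V\times\R$. We first
deform its second component linearly to $b+s-\frac12$, and then its first component linearly to
$u$. By the previous paragraph and \eqref{sweep}, the image of the boundary avoids $(a,b)$
throughout. So the map has degree $\pm1$ at $(a,b)$, and this point is a stable value. Thus (b)
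holds. \QED


\section{Proof of Theorem \ref{dense}}\label{dense sec}

\subsection{The main argument}
Openness is Theorem \ref{stable}(ii). Density is obtained from the following proposition.

\begin{proposition}\label{null}
Let $f\in\D^r$ and $\dim AC_f(x)=k<d$. Then there are a point $z\in AC_f(x)$, a family
$f_\theta\in\D^r$ of the form \eqref{family}, and a neighborhood $\mathcal O$ of $(0,z)$ in
$\R^J\times M$ such that the set
$$
\B=\{(\theta,y)\in\mathcal O\ :\ \dim AC_{f_\theta}(y)\le k\}
$$
projects to a set of measure zero in $\R^J$.
\end{proposition}

Let $\mathcal U\subset\D^r$ be open and nonempty. By Theorem \ref{stable}(i), the integer valued
function $g\mapsto\min_y\dim AC_g(y)$ is lower semicontinuous. Replacing $\mathcal U$ by the open
subset where this function is maximal, we may assume that it equals a constant $k$. If $k=d$, then
for $g\in\mathcal U$ all classes are open, and so $g$ is accessible.

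Suppose that $k<d$. The sets $\Lambda(g)=\{y:\dim AC_g(y)=k\}$ are compact and nonempty, and they
depend upper semicontinuously on $g\in\mathcal U$. An upper semicontinuous map from a Baire space to
the compact subsets of a compact metric space is continuous on a residual set \cite{F}. So $\Lambda$
is continuous at some $f\in\mathcal U$. We apply Proposition \ref{null} to $f$ and a point
$x\in\Lambda(f)$. Since $z\in\Lambda(f)$, continuity implies that $\Lambda(f_\theta)$ meets any given
neighborhood of $z$ for all small $\theta$. Then the projection of $\B$ contains a neighborhood of
$0$, which is a contradiction. Thus the theorem reduces to the proposition.

\subsection{Proof of Proposition \ref{null}}$\;$
\vskip.1cm
\noindent{\it A slowly recurrent point.}
We take a short smooth arc in $W^s(x)$. For large $j$ the map $f^j$ contracts distances on it by at
least a half, so the set of its points with $|f^jz-z|<j^{-2}$ has diameter at most $4j^{-2}$. By the
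Borel--Cantelli lemma, some point $z$ of the arc satisfies $|f^jz-z|\ge j^{-2}$ for all large $j$. In
particular, $z$ is not periodic. Since $f$ is Lipschitz, there is $c_0>0$ such that for all small $R$,
\begin{equation}\label{recurrence}
f^jB(z,R)\cap B(z,R)=\emptyset\quad\text{for }0<|j|\le c_0\log(1/R).
\end{equation}
We use a chart centered at $z$, in which the volume or the symplectic form, if any, is standard.

\vskip.15cm
\noindent{\it Uniform plaques.}
The tangent space $T_z$ of the class contains $E^s_z\oplus E^u_z$ and has dimension $k<d$. So there
is a unit vector $v_*\in E^c_z\setminus T_z$. We take $L$ so small that $v_*\notin\C_L(V)$ for every
$k$-dimensional $V$ with $T_z\subset\C_L(V)$. By Lemma \ref{discs} we fix an $(\eta,\rho)$-disc
$\Delta_u$ at $z$ over some $V$, with $\Delta_0$ constant and $2\eta\le1/C_L$. We choose $\rho$ so small
that Lemma \ref{graph} applies to this disc and to the $(2\eta,\rho)$-discs formed by its shadows, for
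all diffeomorphisms $C^2$ close to $f$. A class of dimension at most $k$ is a countable union of $C^1$
discs, so it carries no $(k+1)$-essential family. Hence $\Delta_u$ satisfies (a), and
$v_*\notin\C:=\C_L(V)$. Let $N$ be the number of vertices of $\Delta_u$.

Consider any family \eqref{family}, and let $p=(\theta,y)\in\B$ be close to $(0,z)$. The shadows
$\Delta_u^p$ form a $(2\eta,\rho)$-disc for $f_\theta$ at $y$, which again satisfies (a). Its plaque
$D_p$ contains $y$. The endpoints of this disc form a compact set in the manifold topology of
$AC_{f_\theta}(y)$, and by invariance of domain $D_p$ is open in that topology. Consequently,
\begin{equation}\label{stay}
\begin{gathered}
\text{a curve in the manifold $AC_{f_\theta}(y)$ that starts in $D_p$}\\
\text{and stays in $B(z,\rho/3)$ remains in $D_p$.}
\end{gathered}
\end{equation}

\vskip.15cm
\noindent{\it The perturbation.}
We fix $C_1$ with $\kappa^{C_1\log(1/s)}\le s^2$ for $0<s<1$, where $\kappa$ is from
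Lemma \ref{parameter}. We then set
$$
N_1=\lceil N(4C_1/c_0+1)\rceil,\qquad n=(d+1)N_1+1,\qquad J=(d+1)n .
$$
These numbers do not depend on the small scale $s$ that we now introduce, and $o(1)$ refers to
$s\to0$.

We take unit vectors $e^s\in E^s_z$ and $e^u\in E^u_z$ and a zigzag path $z=z_0,z_1,\dots,z_{2J}$. Its
legs are alternately stable and unstable, with displacements $se^s+o(s)$ and $se^u+o(s)$. For
$1\le l\le d+1$ let $\zeta_l$ be its initial part with $2ln$ legs.

For $1\le i\le J$ let $X_i$ be a translated and rescaled copy of a fixed compactly supported vector
field, divergence free or Hamiltonian if required, such that
$$
X_i(z_{2i-1})=v_*,\qquad\|X_i\|_0\le C,\qquad\|X_i\|_1\le C/s .
$$
We choose the supports to be disjoint, each containing just one vertex of the zigzag. The vertices and
the supports lie in $B(z,Cs)$, which by \eqref{recurrence} has no returns up to time
$\frac12c_0\log(1/s)$ for small $s$. We define $f_\theta$ by \eqref{family}.

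For a path $\w$ of $f$ we write $P_\w(X,0)=(X,\Xi_\w X)$. The vector $\Xi_\w X$ is the sum of the
vectors $\Xi X$ of the legs, each transported by the maps $H$ of the later legs. On the zigzag these
maps are $\Id+o(1)$ and the legs have length $O(s)$. The vertex $z_{2i-1}$ ends a stable leg and starts
an unstable one. So Lemma \ref{parameter} with $T=\frac12c_0\log(1/s)$ gives
\begin{equation}\label{zigzag}
\Xi_{\zeta_l}X_i=\begin{cases}-v_*+o(1)&\text{if }i\le ln,\\ o(1)&\text{if }i>ln.\end{cases}
\end{equation}

We say that $u$ {\em touches} $i$ if the $f^j$-image of some vertex of $\Delta_u$ lies in the support of
$X_i$ for some $|j|\le C_1\log(1/s)$. By the absence of returns, each $u$ touches at most $N_1$ indices.
If $u$ does not touch $i$, then Lemma \ref{parameter} with $T=C_1\log(1/s)$ gives
\begin{equation}\label{untouched}
|\Xi_{\Delta_u}X_i|\le Cs^2(1+1/s)=o(1)\quad\text{uniformly in }u.
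\end{equation}

Let $u_1,\dots,u_{d+1}\in B_V(\rho)$ be arbitrary. As $n>(d+1)N_1$, for each $l$ there is an index
$i_l\in((l-1)n,\,ln]$ touched by none of them. Let $W\subset\R^J$ be the coordinate subspace spanned by
$X_{i_1},\dots,X_{i_{d+1}}$. If $w=\sum w_lX_{i_l}$ and $\max|w_l|=1$, then $|w_1+\dots+w_l|\ge1/2$ for
some $l$. By \eqref{zigzag} and \eqref{untouched},
$$
(P_{\zeta_l}-P_{\Delta_{u_l}})(w,0)=-(w_1+\dots+w_l)\,v_*+o(1).
$$
Here and below we drop the parameter components, which cancel, and we read vectors in the chart. We now
fix $s$ so small that this vector is at a definite distance from $\C$ and the zigzag lies in
$B(z,\rho/10)$. By the continuity in Proposition \ref{holonomy}, there is a neighborhood $\mathcal O$ of
$(0,z)$ with the following property.
\begin{itemize}
\item[$(\star)$] For any $p\in\mathcal O$ and $u_1,\dots,u_{d+1}$ there is a $(d+1)$-dimensional
coordinate subspace $W\subset\R^J$ such that each nonzero $w\in W$ satisfies
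$(P_{\zeta_l^p}-P_{\Delta^p_{u_l}})(w,0)\notin\C$ for some $l$.
\end{itemize}
We shrink $\mathcal O$ so that \eqref{stay} holds for $p\in\B$, and so that the shadows from points of
$\mathcal O$ are close to the original paths compared with $\rho$.

\vskip.15cm
\noindent{\it The dimension count.}
Fix $p\in\B$. By \eqref{stay}, the path $\zeta_l^p$ ends in $D_p$. Hence it has the same endpoint as
$\Delta^p_{u_l}$ for some $u_l$, and $|u_l|\le\rho/4$. Let $W=W(p)$ be given by $(\star)$ for these $u_l$.

Let $q\in\B$ be close to $p$, and take the shadows from $q$ of $\zeta_l^p$ and of $\Delta^p_{u_l}$. Both end
in $D_q$. For the first one this follows from \eqref{stay} applied to the path itself. For the second we
apply \eqref{stay} first to the shadow of $\Delta^p_0$, which stays near $z$, and then to the curve of
endpoints of the shadows of $\Delta^p_{tu_l}$, $0\le t\le1$. Thus the difference of the two endpoints lies
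in $\C$. By Proposition \ref{holonomy}(iii) it equals
$$
(P_{\zeta_l^p}-P_{\Delta^p_{u_l}})(q-p)+o(|q-p|).
$$
Since $\C$ is a closed cone, $(\star)$ shows that no limit of the directions $(q-p)/|q-p|$, as $q\to p$ in
$\B$, lies in $W\times\{0\}$.

Let $\Pi_W$ be the orthogonal projection of $\R^J\times\R^d$ along $W\times\{0\}$. Its range has dimension
$J+d-(d+1)=J-1$. We have shown that $\B$ is the union, over the finitely many $W$ and over $m\ge1$, of the
sets
$$
\{p\in\B\ :\ |\Pi_W(q-p)|\ge|q-p|/m\ \text{ for all $q\in\B$ with }|q-p|<1/m\}.
$$
The map $\Pi_W$ is bi-Lipschitz on every subset of such a set with diameter less than $1/m$. Therefore
$\B$ has Hausdorff dimension at most $J-1$, and its projection to $\R^J$ has measure zero. This proves
Proposition \ref{null} and with it Theorem \ref{dense}. \QED


\begin{thebibliography}{BHHTU}

\bibitem[ACW]{ACW} A. Avila, S. Crovisier, A. Wilkinson. {\em $C^1$ density of stable ergodicity.}
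Adv. Math. 379 (2021).

\bibitem[AV]{AV} A. Avila, M. Viana. {\em Stable accessibility with 2-dimensional center.}
Ast\'erisque 416 (2020).

\bibitem[BHHTU]{BHHTU} K. Burns, F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Talitskaya, R. Ures.
{\em Density of accessibility for partially hyperbolic diffeomorphisms with one-dimensional center.}
Discrete Contin. Dyn. Syst. 22 (2008).

\bibitem[BW]{BW10} K. Burns, A. Wilkinson. {\em On the ergodicity of partially hyperbolic systems.}
Ann. of Math. 171 (2010).

\bibitem[D]{D} Ph. Didier. {\em Stability of accessibility.} Ergodic Theory Dynam. Systems 23 (2003).

\bibitem[DW]{DW} D. Dolgopyat, A. Wilkinson. {\em Stable accessibility is $C^1$ dense.}
Ast\'erisque 287 (2003).

\bibitem[F]{F} M. K. Fort. {\em Points of continuity of semi-continuous functions.}
Publ. Math. Debrecen 2 (1951).

\bibitem[HHU07]{HHU07} F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures. {\em A survey of partially
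hyperbolic dynamics.} Fields Inst. Commun. 51 (2007).

\bibitem[HHU08]{HHU08} F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures. {\em Accessibility and stable
ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle.} Invent. Math. 172 (2008).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub. {\em Invariant manifolds.} Lecture Notes in Math. 583,
Springer, 1977.

\bibitem[KS]{KS} B. Kalinin, V. Sadovskaya. {\em Periodic data rigidity for cocycles and hyperbolic
automorphisms.} arXiv:2604.13401.

\bibitem[LP]{LP} M. Leguil, L. P. Pi\~neyr\'ua. {\em Accessibility for dynamically coherent partially
hyperbolic diffeomorphisms with 2D center.} Preprint (2021).

\bibitem[LZ]{LZ} M. Leguil, Z. Zhang. {\em $C^r$-prevalence of stable ergodicity for a class of partially
hyperbolic systems.} J. Eur. Math. Soc. 24 (2022).

\bibitem[PS97]{PS97} C. Pugh, M. Shub. {\em Stably ergodic dynamical systems and partial hyperbolicity.}
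J. Complexity 13 (1997).

\bibitem[PS00]{PS00} C. Pugh, M. Shub. {\em Stable ergodicity and julienne quasi-conformality.}
J. Eur. Math. Soc. 2 (2000).

\bibitem[PSW]{PSW} C. Pugh, M. Shub, A. Wilkinson. {\em H\"older foliations.} Duke Math. J. 86 (1997).

\bibitem[RSS]{RSS} D. Repov\v{s}, A. Skopenkov, E. \v{S}\v{c}epin. {\em $C^1$-homogeneous compacta in
$\R^n$ are $C^1$-submanifolds of $\R^n$.} Proc. Amer. Math. Soc. 124 (1996).

\bibitem[RV]{RV} J. Rodriguez Hertz, C. V\'asquez. {\em Structure of accessibility classes.}
Discrete Contin. Dyn. Syst. 40 (2020).

\bibitem[W]{W} A. Wilkinson. {\em The cohomological equation for partially hyperbolic diffeomorphisms.}
Ast\'erisque 358 (2013).

\bibitem[Y]{Y} H. Yamabe. {\em On an arcwise connected subgroup of a Lie group.} Osaka Math. J. 2 (1950).

\end{thebibliography}

\end{document}
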